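\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\pa}{\partial}
\newcommand{\ov}{\overline}
\newcommand{\ba}{\setminus}
\newcommand{\wh}{\widehat}
\newcommand{\X}{\mathcal X}
\newcommand{\Z}{\mathcal Z}
\newcommand{\Hp}{\mathcal H}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\title{\bf Recovery of an embedded obstacle and an arbitrary surrounding medium in the plane from one incident direction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the recovery of an obstacle and its surrounding medium from the far-field pattern for one incident direction and an interval of wavenumbers. In two and three dimensions these data determine a Lipschitz obstacle, and whether it is sound-soft or sound-hard. In two dimensions they also determine an arbitrary bounded medium around a sound-hard Lipschitz obstacle, or around a sound-soft obstacle with analytic boundary. Without an obstacle, every planar medium of one sign, and a generic planar medium, is distinguished from all other scatterers. The main observation is that in even dimensions the logarithm of the wavenumber can be treated as an independent variable. It also implies that the data for one direction determine those for the opposite direction. With a theorem of Rakesh and Salo, this gives uniqueness in the fixed angle problem for smooth, real, compactly supported potentials in every even dimension.
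\end{abstract}

\section{Introduction}

This article deals with the identification of a buried obstacle, and of the inhomogeneous medium around it, by acoustic waves sent in from a single direction. The measurements depend on as many variables as the medium does, so the problem is formally determined.

The model is as follows. Let $D\subset\R^n$, $n=2,3$, be either empty or a bounded Lipschitz domain with connected exterior. Let $V\in L^\infty(\R^n\ba\ov D)$ have bounded support and satisfy $\Im V\ge0$. For $k>0$ and $d\in\mathbb S^{n-1}$, the total field $u=e^{ikx\cdot d}+u^s$ is the unique $H^1_{loc}$ solution of
\begin{equation}\label{helm}
\big(\Delta+k^2(1+V)\big)u=0\ \text{ in }\R^n\ba\ov D,\qquad \mathcal B[u]=0\ \text{ on }\pa D,
\end{equation}
for which $u^s$ satisfies the Sommerfeld radiation condition. Here $\mathcal B[u]=u$ for a sound-soft obstacle and $\mathcal B[u]=\pa_\nu u$ for a sound-hard one. We call $(D,\mathcal B,V)$ a scatterer, and write $u^\infty(\hat x,k,d)$ for the far-field pattern of $u^s$. Two scatterers have \emph{the same data} if, for one fixed $d$, their far-field patterns agree for $(\hat x,k)$ in a nonempty open subset of $\mathbb S^{n-1}\times\R_+$. By analyticity they then agree for all $\hat x$ and $k$. We refer to \cite{CK,LL} for these standard facts.

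H\"ahner \cite{Ha} used the limit $k\to0$ to recover a planar sound-soft obstacle from one direction, but needed all directions for the medium. The closest work to ours is that of Liu and Liu \cite{LL}. They proved that the data determine $D$ when its type is known, assuming in the sound-hard case an admissibility condition on the two obstacles being compared. They recovered $V$ when both media are harmonic in a common domain around $D$ and satisfy the boundary condition of the obstacle. For related results on obstacles in a known background, see \cite{Is,Ra}.

When $D=\emptyset$, our problem is the fixed angle problem for a velocity, which is open in general. Uniqueness is known for sound speeds close to a constant, and a constant speed can be distinguished from all other smooth speeds; see \cite{MPS,ORS} and their references. For Schr\"odinger potentials there are results for small or generic potentials \cite{BC,St}. Rakesh and Salo \cite{RS} proved uniqueness from two opposite directions, and from one direction under symmetry or control conditions. The recent paper \cite{HZ} on the recovery of supports also uses two opposite directions.

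We prove three uniqueness results.
\begin{itemize}
\item For $n=2,3$, the data determine $D$ and $\mathcal B$, with no admissibility condition (Theorem \ref{thm:obs}).
\item For $n=2$, they determine an \emph{arbitrary} $V$ if $D$ is sound-hard, or if $D$ is sound-soft with analytic boundary. If $D=\emptyset$, they determine every $V$ of one sign, every absorbing $V$, and a generic real $V$. Nothing is assumed about the competing scatterer (Theorem \ref{thm:med}).
\item In every even dimension, one incident direction determines a real potential in $C_c^\infty$ (Theorem \ref{thm:pot}).
\end{itemize}
We do not settle the recovery of the medium in three dimensions. Section 5 lists the cases that remain open.

Like \cite{Ha,LL}, we work at low wavenumbers. In even dimensions the field depends on $k$ through $k$ and $\log k$. Its continuation to the logarithmic cover is well known \cite{CH,SW}. We use this continuation to replace $\log k$ by a free parameter $L$, so that one incident wave yields a whole family of solutions at each wavenumber. Letting $k\to0$ and $L\to\infty$ together, we obtain orthogonality relations for the difference of two media against harmonic functions of every degree. These relations are inverted by complex analysis.

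Section 2 collects facts on boundary operators and moments. Section 3 contains the representation of the field and the separation of the logarithm. The uniqueness theorems are proved in Section 4 and discussed in Section 5.

\section{Preliminaries on boundary operators and moments}

\subsection{Boundary operators}

Hats refer to a second scatterer. After a rotation and a dilation, $x\cdot d=x_1$ and both scatterers lie in a compact subset of the unit ball $B$. Put $\X=H^{1/2}(\pa B)$.

By the Poincar\'e inequality there is $k_0>0$ such that, for complex $|k|<k_0$, problem \eqref{helm} in $B\ba\ov D$ has a unique solution with any given trace $\phi\in\X$. Let $\Lambda(k)\phi$ be its normal derivative on $\pa B$. For $k=0$ we denote the solution by $U_\phi$; it does not depend on $V$. Let $\Lambda_0(k)$ be the corresponding operator with no scatterer, and set
\[
A(k)=\Lambda(k)-\Lambda_0(k).
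\]
The difference of the two solutions vanishes on $\pa B$ and solves the Helmholtz equation nearby. Hence, for every $t$, $A(k):\X\to H^t(\pa B)$ is an even holomorphic function of $k$. If the two obstacles and their types coincide, Green's formula gives
\begin{equation}\label{green}
\int_{\pa B}\psi\,(A-\wh A)(k)\phi\,ds=-k^2\int_{B\ba\ov D}(V-\wh V)U_\phi U_\psi\,dx+O(k^4)\|\phi\|_\X\|\psi\|_\X .
\end{equation}

Let $S_k$ be the single-layer operator on $\pa B$ for the radiating fundamental solution. For $n=3$ it is entire in $k$, and $S_k=S_0+\frac{ik}{4\pi}\int_{\pa B}\cdot\,ds+O(k^2)$. For every even $n$, the series for the Hankel function gives
\begin{equation}\label{split}
S_k=S^0(k)+(\log k)\,S^1(k),
\end{equation}
where $S^0$ and $S^1$ are even entire functions of $k$. Their kernels are integrable and rotation invariant, so they act boundedly on every $H^t(\pa B)$. For $n=2$ and $e_l=e^{il\theta}$ we have on $\pa B$
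\begin{equation}\label{symbols}
S^1(k)e_l=-J_l(k)^2e_l,\qquad S^0(0)e_l=\frac{e_l}{2|l|}\ \ (l\ne0),\qquad e^{ikx_1}=\sum_{l\in\mathbb Z} i^{|l|}J_{|l|}(k)e_l .
\end{equation}
Recall that $|J_l(k)|\le (k/2)^{|l|}/|l|!$ for $k>0$, and that $|J_l(k)|\asymp k^{|l|}$ as $k\to+0$.

\subsection{Two lemmas on moments}

We shall use the following fact twice.
\begin{itemize}
\item[(M)] A compactly supported complex measure $\mu$ on $[0,\infty)$ with $\int t^m\,d\mu=O(\rho^m)$ is supported in $[0,\rho]$.
\end{itemize}
Indeed, its Cauchy transform extends holomorphically to the exterior of the disc of radius $\rho$.

For a bounded holomorphic function $E\not\equiv0$ on $\{\Re s>0\}$, the \emph{mean type} is $\limsup_{s\to+\infty}s^{-1}\log|E(s)|$. It is the exponent of the exponential factor in the canonical factorisation of $E$, and is therefore additive under products \cite[Theorems 9 and 10]{dB}.

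\begin{lemma}\label{lem:slow}
Let finitely many bounded holomorphic functions on $\{\Re s>0\}$ have mean type zero, and let $0<\epsilon<1$. There are arbitrarily large integers $m$ such that each of these functions $E$ satisfies
\[
|E(m)|\ge e^{-\epsilon m},\qquad |(\log|E|)'|\le\epsilon\ \text{ on }[m-2,m].
\]
\end{lemma}

\begin{proof}
We may assume that all the functions are bounded by $1$. Let $\delta>0$. Their product has mean type zero, so there are arbitrarily large $s_0$ with $|E(s_0)|\ge e^{-\delta s_0}$ for each $E$.

Fix $E$, and let $z_1,\dots,z_K$ be its zeros in $|s-s_0|\le s_0/2$. By Jensen's formula, $K\le\delta s_0/\log2$. Write $E=PH$ with $P=\prod_j(s-z_j)/s_0$. The maximum principle gives $|H|\le2^K\le e^{\delta s_0}$ in $|s-s_0|<s_0$, while $|H(s_0)|\ge e^{-\delta s_0}$. Harnack's inequality for $\delta s_0-\log|H|$ then gives
\[
\big|\log|H|\big|\le C\delta s_0,\qquad |(\log|H|)'|\le C\delta\qquad\text{on }I=[3s_0/4,\,5s_0/4].
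\]

Since $\int_I|\log|P||\le CKs_0$, we have $\log|P|\ge-\epsilon s_0/2$ on $I$ outside a set of measure $CK/\epsilon$. On the real line, $(\log|P|)'$ is the Hilbert transform of a positive measure of mass $\pi K$, namely a sum of Poisson kernels and point masses. By Kolmogorov's weak type inequality, $\{|(\log|P|)'|>\epsilon/2\}$ has measure at most $CK/\epsilon$. Since $(\log|P|)'$ is rational, this set consists of $O(K)$ intervals. Its $3$-neighbourhood therefore also has measure $O(K/\epsilon)$.

For small $\delta$, there is thus a point $x$ with $[x-3,x]\subset I$ that avoids these exceptional sets for all the functions. Take $m=\lfloor x\rfloor$.
\end{proof}

The next lemma inverts the orthogonality relations for a sound-hard obstacle. Step 1 of its proof adapts the determinant argument of Luecking \cite{Lu}. Integrals over $\C$ are taken with respect to area.

\begin{lemma}\label{lem:toep}
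Let $R>1$, and let $f\in L^1(\C)$ have support contained in $\{1\le|w|\le R\}$ and meeting the circle $|w|=R$. There is an infinite set $\mathcal M\subset\mathbb N$ with the following property. If polynomials $p_m(w)=\sum_{j=0}^{m-1}c_{m,j}w^{m-j}$, $m\in\mathcal M$, satisfy
\begin{equation}\label{hyp}
|c_{m,j}|\le C\sqrt{j+1},\qquad \Big|\int f\,p_m\,\ov w^{\,l}\Big|\le CmR^{\max(m,l)}\quad(l\ge1),
\end{equation}
with a fixed $C$, then $c_{m,0}\to0$ and $c_{m,1}\to0$ as $m\to\infty$. The same set $\mathcal M$ can be used for $f(w)$ and for $f(\ov w)$.
\end{lemma}

\begin{proof}
Put $\omega=w/R$ and $\eta=R^{-1/10}$. Let $f_1$ be the restriction of $f$ to $\{|\omega|\ge\eta\}$. For $\Re s>0$ define the matrix
\[
T(s)_{jl}=\eta^{7j+2|l|}\int f_1\,|\omega|^{2s}\omega^{-j}\ov\omega^{\,l},\qquad j\ge0,\ l\in\mathbb Z .
\]
Then $|T(s)_{jl}|\le\|f\|_1\eta^{6j+|l|}$. Let $N_r(s)$ be the $\ell^2$ norm of the family of all $r\times r$ minors $\mathfrak m(s)$ of $T(s)$. The function $E_r(s)=\sum\mathfrak m(s)\ov{\mathfrak m(\ov s)}$ is bounded and holomorphic, and equals $N_r(s)^2$ for real $s$.

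\emph{Step 1: $E_r$ has mean type zero.} Otherwise $N_r(m)=O(\rho^m)$ for some $\rho<1$. Write $\zeta_i=1/\omega_i$. For $j_a,l_a\ge0$, the minor of $T(m)$ with rows $j_1,\dots,j_r$ and columns $-l_1,\dots,-l_r$ is a fixed nonzero multiple of
\[
\int_{\C^r}\prod_i f_1(w_i)\;|\omega_1\cdots\omega_r|^{2m}\det(\zeta_i^{j_a})\,\ov{\det(\zeta_i^{l_a})}.
\]
The determinants $\det(\zeta_i^{j_a})$ span the products of the Vandermonde determinant $\varDelta(\zeta)$ with symmetric polynomials. By (M), for all symmetric polynomials $P$ and $Q$,
\[
\int_{|\omega_1\cdots\omega_r|^2>\rho}\ \prod_i f_1(w_i)\,|\varDelta(\zeta)|^2P(\zeta)\ov{Q(\zeta)}=0 .
\]
By the Stone--Weierstrass theorem, the products $P\ov Q$ span a dense subspace of the symmetric continuous functions. Hence $\prod_i f_1(w_i)=0$ almost everywhere on the region of integration. This is impossible, because the support of $f_1$ meets $|\omega|=1$.

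Lemma \ref{lem:slow} and a diagonal argument now give a set $\mathcal M$, common to $f(w)$ and $f(\ov w)$, along which
\begin{equation}\label{slow}
m^{-1}\log N_r(m)\to0,\qquad N_r(m-i)/N_r(m)\to1\qquad(i=1,2,\ \ r\ge1).
\end{equation}

\emph{Step 2: a relation between rows.} Let $t_j\in\ell^2(\mathbb Z)$ be the rows of $T(m)$. Put $\kappa_j=c_{m,j}\eta^{3j}$ and $v=\sum_j\kappa_jt_j$. Then $\sum_j|\kappa_j|\le C$, and
\[
v_l=\eta^{2|l|}\int f_1\,R^{-m}p_m\,\ov\omega^{\,m+l}.
\]
Note that $|R^{-m}p_m|\le C$ for $|\omega|\le1$. If $l<-m/2$, this gives $|v_l|\le C\eta^{|l|}$. If $l\ge-m/2$, replacing $f_1$ by $f$ changes the integral by at most $C\eta^{m/2}$, and by \eqref{hyp} the resulting integral is at most $CmR^{-m/2}$. Hence $\|v\|\le Cm\eta^{m/2}$.

\emph{Step 3: comparison of minors.} Let $N_{r,i}$ be the $\ell^2$ norm of the $r\times r$ minors of $T(m)$ that use only rows $j\ge i$. Since
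\[
T(m)_{j+i,l}=\eta^{7i+2|l|-2|l+i|}\,T(m-i)_{j,l+i},
\]
we have
\begin{equation}\label{shift}
\eta^{9ir}N_r(m-i)\le N_{r,i}\le\eta^{5ir}N_r(m-i).
\end{equation}
Take the exterior product of $\kappa_it_i=v-\sum_{j\ne i}\kappa_jt_j$ with $r-1$ rows of index greater than $i$, and take the $\ell^2$ norm over all choices of those rows. For $i=0$ and $i=1$, the triangle inequality gives
\[
|\kappa_0|N_{r,0}\le CN_{r,1}+C_r\|v\|,\qquad
|\kappa_1|N_{r,1}\le CN_{r,2}+|\kappa_0|N_{r,0}+C_r\|v\|,
\]
where $C$ is independent of $r$. By \eqref{slow} and \eqref{shift}, the first inequality yields $\limsup|\kappa_0|\le C\eta^{5r}$ for every $r$. Thus $\kappa_0\to0$. The second then yields $\limsup|\kappa_1|\le C\eta^{r}$ for every $r$. Thus $\kappa_1\to0$.
\end{proof}

\section{Integral representation and separation of the logarithm}

We first reduce the forward problem to an equation on $\pa B$, of the type used by Nachman \cite{Na}.

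\begin{lemma}\label{lem:rep}
For $0<k<k_0$, the operator $I+S_kA(k)$ is invertible on $\X$, and the trace $\phi$ of the total field satisfies
\begin{equation}\label{bie}
\phi+S_kA(k)\phi=e^{ikx\cdot d}\quad\text{on }\pa B .
\end{equation}
Two scatterers have the same far-field pattern for given $k$ and $d$ if and only if $(A-\wh A)(k)\phi=0$.
\end{lemma}

\begin{proof}
Suppose that $\phi+S_kA\phi=u^i$ on $\pa B$, where $u^i$ is the plane wave or zero. Let $v$ be the single-layer potential with density $-A\phi$. In $B$, the function $u^i+v$ solves the Helmholtz equation with trace $\phi$. By the jump relation, its exterior normal derivative is $\Lambda_0\phi+A\phi=\Lambda\phi$. So $u^i+v$ outside $B$, together with the solution of \eqref{helm} in $B\ba\ov D$ with trace $\phi$, solves the scattering problem.

For $u^i=0$, uniqueness for that problem gives $\phi=0$. Since $S_kA$ is compact, invertibility and \eqref{bie} follow.

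If the far-field patterns agree, Rellich's lemma shows that the total fields have the same Cauchy data on $\pa B$. Hence $(A-\wh A)\phi=0$. Conversely, if $(A-\wh A)\phi=0$, then $\phi$ solves \eqref{bie} for both scatterers, and the two potentials $v$ coincide.
\end{proof}

For even $n$, motivated by \eqref{split}, we define
\[
M(k,L)=I+\big(S^0(k)+L\,S^1(k)\big)A(k),\qquad |k|<k_0,\ L\in\C .
\]
This operator is even in $k$. It differs from $I$ by a trace class operator on $\X$, because $A(k)$ is smoothing.

\begin{theorem}\label{thm:log}
Let $n$ be even, and let two scatterers have the same data. Whenever $M(k,L)$ is invertible,
\begin{equation}\label{free}
(A-\wh A)(k)\,M(k,L)^{-1}e^{\pm ikx\cdot d}=0 .
\end{equation}
In particular, the far-field patterns also agree for the incident direction $-d$ and all $k>0$.
\end{theorem}

\begin{proof}
Fix a bounded linear functional $\lambda$ on $\X$. Let $Q(k)$ be the rank one operator $\phi\mapsto\lambda\big((A-\wh A)(k)\phi\big)\,e^{ikx\cdot d}$. Using Fredholm determinants, define
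\[
\Theta(k,L)=\det\big(M(k,L)+Q(k)\big)-\det M(k,L).
\]
This function is holomorphic on $\{|k|<k_0\}\times\C$. Where $M$ is invertible,
\[
\Theta=\det M\cdot\lambda\big((A-\wh A)M^{-1}e^{ikx\cdot d}\big).
\]
By Lemma \ref{lem:rep}, $\Theta(e^L,L)=0$ for real $L<\log k_0$, and hence for all $L$ with $\Re L<\log k_0$. Therefore, for fixed $k\ne0$, the entire function $\Theta(k,\cdot)$ vanishes at every point of $\log k+2\pi i\mathbb Z$.

Let $K_0$ and $K_1$ be trace class operators, and denote singular values by $s_j$. The inequalities of Weyl and Ky Fan give, for every $\epsilon>0$,
\[
|\det(I+K_0+LK_1)|\le\prod_j\big(1+s_j(K_0)\big)^2\big(1+|L|s_j(K_1)\big)^2\le C_\epsilon e^{\epsilon|L|}.
\]
So $\Theta(k,\cdot)$ has exponential type zero. By Jensen's formula, a nonzero function of type zero has $o(\rho)$ zeros in $|L|\le\rho$. Hence $\Theta\equiv0$.

Since $\lambda$ is arbitrary, \eqref{free} holds with the plus sign. Since $A$, $\wh A$ and $M$ are even in $k$, replacing $k$ by $-k$ gives the minus sign. For $L=\log k$, Lemma \ref{lem:rep} now shows that the far-field patterns for $-d$ agree when $0<k<k_0$. By analyticity they agree for all $k>0$.
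\end{proof}

\section{Unique recovery results}

\subsection{Low-wavenumber asymptotics}

We begin with the limit in which $L$ is fixed.

\begin{lemma}\label{lem:first}
Let $n=2,3$, and let two scatterers have the same data. There is an $\X$-valued holomorphic function $\phi(k)=\phi_0+k\phi_1+\cdots$ near $k=0$ such that $(A-\wh A)(k)\phi(k)=0$. Moreover:
\begin{enumerate}
\item[(i)] $\phi_1$ is smooth, $(A-\wh A)(0)\phi_1=0$, and $U_{\phi_1}$ is not constant;
\item[(ii)] $\phi_0=1$ if $D$ is sound-hard or empty.
\end{enumerate}
\end{lemma}

\begin{proof}
For $n=3$, put $M(k)=I+S_kA(k)$ and $S_*=S_0$. For $n=2$, put $M(k)=M(k,L_0)$, where $L_0$ is chosen so that $S_*=S^0(0)+L_0S^1(0)$ fixes the constants. In both cases
\[
M(0)=S_*\big(\Lambda(0)+S_*^{-1}-\Lambda_0(0)\big).
\]
On spherical harmonics of degree $l$, the operator $S_*^{-1}-\Lambda_0(0)$ equals $l+1$ if $n=3$, and $\max(l,1)$ if $n=2$. Since $\Lambda(0)\ge0$, the operator $M(0)$ is injective, and hence invertible.

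Set $\phi(k)=M(k)^{-1}e^{ikx_1}$. Then $(A-\wh A)\phi=0$, by Lemma \ref{lem:rep} if $n=3$ and by Theorem \ref{thm:log} if $n=2$. As $A-\wh A$ is even in $k$, we get $(A-\wh A)(0)\phi_1=0$. Also,
\[
M(0)\phi_0=1,\qquad M(0)\phi_1=ix_1+\text{constant}.
\]
In particular $\phi_1$ is smooth. Finally, if $U_\psi$ is constant, then $A(0)\psi=0$, so $M(0)\psi=\psi$ is constant. This completes (i). Taking $\psi=1$ gives (ii).
\end{proof}

Now let $n=2$ and $z=x_1+ix_2$. Let $\Hp_m$ be the space of complex harmonic polynomials of degree at most $m$. When the two obstacles and their types coincide, put
\[
\Z=\Big\{U_\phi:\ \phi\in\X,\ \ \int(V-\wh V)U_\phi U_\psi\,dx=0\ \text{ for all }\psi\in\X\Big\}.
\]
By \eqref{green} and Lemma \ref{lem:first},
\begin{equation}\label{one}
1\in\Z\quad\text{if $D$ is sound-hard or empty.}
\end{equation}
Letting $L$ grow as $k\to0$ produces further elements of $\Z$.

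\begin{lemma}\label{lem:limit}
Let $n=2$. Suppose that two scatterers have the same data, and that their obstacles and types coincide. Let $m\ge1$.
\begin{enumerate}
\item[(i)] If $D\ne\emptyset$, some nonzero $U\in\Z$ extends harmonically to $\R^2\ba\ov D$ with
\[
U=h+O(|x|^{-m}),\qquad h\in\Hp_{m-1}+\C\,\Re z^m.
\]
\item[(ii)] If $D\neq\emptyset$ and $m\ge2$, some nonconstant $U\in\Z$ extends harmonically to $\R^2\ba\ov D$ with
\[
U=h+O(|x|^{1-m}),\qquad h\in\Hp_m.
\]
\item[(iii)] If $D=\emptyset$, then $\Z$ contains a nonzero $h\in\Hp_{m-1}+\C\,\Re z^m$ such that $\int Vhp\,dx=0$ for all $p\in\Hp_{m-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\tau=0$ if $D\ne\emptyset$, and $\tau=2$ if $D=\emptyset$. Then $k^{-\tau}A(k)$ is holomorphic at $0$. For small $k>0$, the entire function $\det M(k,\cdot)$ is nonzero at $\log k$. So we can choose $L$ such that $M(k,L)$ is invertible and
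\[
k^{1-2m}\le k^\tau L\le2k^{1-2m}.
\]
Let $b$ be a nonzero linear combination of $e^{ikx_1}$ and $e^{-ikx_1}$, and let $\phi=M(k,L)^{-1}b$. In cases (i) and (iii), choose $b$ to contain only Fourier modes of the parity of $m$. In case (ii), choose $b$ so that $\phi$ has mean zero. Normalise so that $\|\phi\|_\X=1$. By Theorem \ref{thm:log}, $(A-\wh A)(k)\phi=0$.

Put $y=k^{-\tau}A(k)\phi$ and $a=\phi+S^0(k)A(k)\phi$. As $k\to0$, $y$ is bounded in every $H^t$ and $a$ is bounded in $\X$. By \eqref{symbols}, their Fourier coefficients satisfy
\begin{equation}\label{modes}
a_l-\mu_ly_l=b_l,\qquad \mu_l=k^\tau LJ_l(k)^2\asymp k^{2|l|+1-2m}.
\end{equation}
Here $\mu_l=O(k)$ uniformly for $|l|\ge m$. Also $b_l=b_{-l}$, and $|b_l|/|J_l(k)|$ depends only on the parity of $l$.

Taking $l=m$ and $l=m-1$ in \eqref{modes} gives $b_m=O(1)$ and $b_{m-1}=O(k^{-1})$. Therefore $b_l=O(k^{|l|-m})$ for each $l$, and $\sum_{|l|>m}b_le_l\to0$ in $\X$. Returning to \eqref{modes}, we find
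\[
\sum_{|l|>m}a_le_l\to0\ \text{ in }\X,\qquad a_m-a_{-m}\to0,\qquad y_l=O(k^{m-1-|l|})\ \ (|l|\le m-1).
\]
In cases (i) and (iii) we have $b_{\pm(m-1)}=0$, so also $y_{\pm(m-1)}=O(k)$.

It follows that $a$, and hence $\phi=a-S^0A\phi$, converges in $\X$ along a sequence $k\to0$. We keep the same letters for the limits. Then $\|\phi\|_\X=1$, and $U_\phi\in\Z$ by \eqref{green}. The limit $a$ is the trace of some $h\in\Hp_{m-1}+\C\,\Re z^m$. We have $y_l=0$ for $|l|\le m-1$ in cases (i) and (iii), and for $|l|\le m-2$ in case (ii).

If $D\ne\emptyset$, then $y=A(0)\phi$ and $y_0=0$. By \eqref{symbols}, the harmonic function
\[
h-\sum_{l\ne0}\frac{y_l}{2|l|}\,|x|^{-|l|}e^{il\theta},\qquad |x|>1,
\]
has trace $\phi$ and normal derivative $\Lambda_0(0)\phi+y=\Lambda(0)\phi$. It therefore extends $U_\phi$. This proves (i). It also proves (ii), since a nonzero $\phi$ of mean zero is not constant.

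If $D=\emptyset$, then $a=\phi$, so $U_\phi=h$. Formula \eqref{green}, applied to $V$ and the zero medium, gives $\int_{\pa B}py\,ds=-\int Vhp\,dx$ for harmonic polynomials $p$. This proves (iii).
\end{proof}

\subsection{Recovery of the embedded obstacle}

\begin{theorem}\label{thm:obs}
Let $n=2,3$. If two scatterers have the same data, then $D=\wh D$. If this obstacle is nonempty, then $\mathcal B=\wh{\mathcal B}$.
\end{theorem}

\begin{proof}
We follow the comparison argument of \cite{LL}. The point to be justified is Green's formula between the two boundaries. We count an empty obstacle as sound-soft.

Take $\phi_1$ from Lemma \ref{lem:first}, and let $U=U_{\phi_1}$ and $\wh U=\wh U_{\phi_1}$. These functions have the same Cauchy data on $\pa B$. So they agree on the component $G$ of $B\ba(\ov D\cup\ov{\wh D})$ adjacent to $\pa B$, and neither is constant. Put $W=B\ba(\ov D\cup\ov G)$. We claim that
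\begin{equation}\label{energy}
\int_W|\nabla U|^2\,dx=0 .
\end{equation}
The set $\pa G$ has measure zero. Moreover, near each point of $B\ba\ov D$, the indicator $1_G$ equals $0$, $1$, or the indicator of the exterior of $\wh D$. This is because the exterior of a Lipschitz domain is locally connected at its boundary.

{\bf Sound-soft $\wh D$.} By this local description, $v=1_WU=U-1_G\wh U$ lies in $H^1(B\ba\ov D)$ and has gradient $1_W\nabla U$. It vanishes near $\pa B$. If $D$ is sound-soft, then $v$ also has zero trace on $\pa D$, since $|v|\le|U|$. So $\ov v$ is an admissible test function for $U$, which gives \eqref{energy}.

{\bf Sound-hard $\wh D$.} Now the field $Y=1_W\nabla U=\nabla U-1_G\nabla\wh U$ is divergence free in $B\ba\ov D$ and vanishes near $\pa B$. If $D$ is sound-soft, testing with $\ov U$ gives \eqref{energy}.

If $D$ is sound-hard, it suffices by density to show that $\int Y\cdot\nabla\varphi=0$ for all smooth $\varphi$ on $\R^n$. By a partition of unity, we may assume that $\varphi$ is supported in a small cylinder where the exterior of $D$ is $\{x_n>\gamma(x')\}$, with $\gamma$ Lipschitz. Testing with $\varphi\min\{1,(x_n-\gamma(x'))/\epsilon\}$ gives
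\[
\Big|\int Y\cdot\nabla\varphi\Big|\le\limsup_{\epsilon\to0}\frac C\epsilon\int_0^\epsilon\!\!\int\big|\nabla U(x',\gamma(x')+t)\cdot(-\nabla\gamma(x'),1)\big|\,dx'\,dt .
\]
The Neumann data of $U$ are square integrable. By \cite{JK,Ve}, the nontangential maximal function of $\nabla U$ is then in $L^2(\pa D)$, and $\nu\cdot\nabla U$ has nontangential limit zero almost everywhere on $\pa D$. So the right side vanishes by dominated convergence, and \eqref{energy} follows.

Since $U$ is analytic and nonconstant on the connected set $B\ba\ov D$, \eqref{energy} forces the open set $W$ to be empty. Hence $\wh D\subset\ov D$, and by symmetry $D=\wh D$. If the obstacle were nonempty and the types differed, $U=\wh U$ would have zero Cauchy data on $\pa D$. Its extension by zero would be harmonic in $B$, and so $U=0$, a contradiction.
\end{proof}

\subsection{Recovery of the surrounding medium}

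\begin{theorem}\label{thm:med}
Let $n=2$, and let $(D,\mathcal B,V)$ satisfy one of the following conditions:
\begin{enumerate}
\item[(i)] $D$ is nonempty and sound-hard;
\item[(ii)] $D$ is nonempty and sound-soft, and $\pa D$ is real-analytic or is symmetric about a line parallel to $d$;
\item[(iii)] $D=\emptyset$, and the bilinear form $(p,p')\mapsto\int Vpp'\,dx$ is nondegenerate on $\Hp_m$ for all large $m$.
\end{enumerate}
Then every scatterer with the same data coincides with $(D,\mathcal B,V)$.
\end{theorem}

Conditions (i) and (ii) place no restriction on $V$. The condition on $V$ in (iii) holds whenever $\Re(e^{i\alpha}V)$ is nonnegative and not identically zero for some real $\alpha$, as one sees by taking $p'=\ov p$. This covers every nonzero $V$ with $V\ge0$, $V\le0$ or $\Im V\not\equiv0$.

The condition is also generic. Let $V$ be arbitrary, and let $\chi\ge0$ be a nonzero medium. The determinant on $\Hp_m$ of the form for $V+t\chi$ is a nonzero polynomial in $t$. So $V+t\chi$ satisfies (iii) for all but countably many real $t$.

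\begin{proof}
By Theorem \ref{thm:obs} the obstacles and their types coincide, so Lemma \ref{lem:limit} applies.

{\bf Empty $D$.} Put $f=V-\wh V$. By \eqref{one}, $\int f\,\ov z^{\,l}=0$ for all $l\ge0$. For large $m$, nondegeneracy shows that the polynomial $h$ of Lemma \ref{lem:limit}(iii) is not in $\Hp_{m-1}$. Thus $h=p_m+\ov{p'_m}$ with holomorphic polynomials $p_m,p'_m$ and $\deg p_m=m$. It follows that
\[
\int fp_m\ov z^{\,l}=\int fh\,\ov z^{\,l}=0\qquad(l\ge0).
\]
So the matrix $\big(\int fz^j\ov z^{\,l}\big)_{j,l\ge0}$ has finite rank. Luecking's theorem \cite{Lu} states that a compactly supported complex measure whose moment matrix has finite rank is a finite combination of point masses. Hence $f=0$.

{\bf Conformal coordinates for nonempty $D$.} Let $z=\Psi(w)=cw+O(1)$, with $c>0$, map $\{|w|>1\}$ conformally onto $\R^2\ba\ov D$. The Faber polynomials $F_j$, of degree $j$, and the Grunsky matrix $\Gamma$ are defined by
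\[
F_j(\Psi(w))=w^j+\sum_{l\ge1}\sqrt{j/l}\;\Gamma_{jl}\,w^{-l},\qquad j\ge1 .
\]
The Grunsky inequality says that $\|\Gamma\|\le1$ on $\ell^2$, and the norm is strictly less than $1$ when $\pa D$ is a quasicircle \cite[Sections 3.1 and 9.4]{Po}. A Lipschitz Jordan curve is a quasicircle, so here $\|\Gamma\|<1$.

Let $\sigma=1$ if $D$ is sound-hard and $\sigma=-1$ if $D$ is sound-soft. Put
\[
g_j=w^j+\sigma\ov w^{\,-j},\qquad g_{-j}=\ov{g_j}\qquad(j\ge1).
\]
By conformal invariance of the Dirichlet integral, each $g_j$, as a function of $x$, is of the form $U_\psi$. Likewise, a function $U=h+O(|x|^{-m'})$ from Lemma \ref{lem:limit}, where $m'=m$ or $m'=m-1$, has the form
\[
U=c_0+\sum_{0<|j|\le m}c_jg_j,
\]
with $c_0=0$ in the sound-soft case.

Let $p=F_j$ or $\ov{F_j}$, with $1\le j<m'$. The flux of $U\nabla p-p\nabla U$ through a large curve around $D$ is zero. Indeed, $h$ and $p$ are harmonic in the whole plane, and the contribution of $U-h$ tends to zero at infinity. Evaluate this flux on a circle in the $w$-plane. With $\xi_j=\sqrt{|j|}\,c_j$, the result is
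\begin{equation}\label{grunsky}
\sigma\xi_{-j}=\sum_{l=1}^m\Gamma_{jl}\xi_l,\qquad \sigma\xi_j=\sum_{l=1}^m\ov{\Gamma_{jl}}\,\xi_{-l}\qquad(1\le j<m').
\end{equation}
Since $\|\Gamma\|<1$, it follows that
\begin{equation}\label{low}
\sum_{0<|j|<m'}|\xi_j|^2\le C\sum_{m'\le|j|\le m}|\xi_j|^2,
\end{equation}
with $C$ independent of $m$.

Put $f=((V-\wh V)\circ\Psi)\,|\Psi'|^2\in L^1$. Suppose that $f\ne0$, and let $R>1$ be the maximum of $|w|$ on its support. By the definition of $\Z$,
\begin{equation}\label{orth}
\int f\,U\,g_l=0\qquad(U\in\Z,\ l\ne0).
\end{equation}
For $j,l\ge1$ we have, on the support of $f$,
\begin{equation}\label{prod}
|g_jg_{-l}-w^j\ov w^{\,l}|\le3R^{\max(j,l)},\qquad |g_{-j}g_{-l}-\ov w^{\,j+l}|\le3R^{\max(j,l)} .
\end{equation}

{\bf Sound-hard $D$.} By \eqref{one} and \eqref{orth}, $\int fg_l=0$ for all $l\ne0$. Hence
\begin{equation}\label{hankel}
\Big|\int fw^l\Big|\le\|f\|_1,\qquad\Big|\int f\ov w^{\,l}\Big|\le\|f\|_1\qquad(l\ge1).
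\end{equation}
For each $m\ge2$, take $U$ from Lemma \ref{lem:limit}(ii) and subtract $c_0$, which is allowed by \eqref{one}. Since $U$ is not constant, \eqref{low} allows the normalisation
\begin{equation}\label{norm}
\max\{|c_m|,|c_{m-1}|,|c_{-m}|,|c_{1-m}|\}=1 .
\end{equation}
Then \eqref{low} gives
\[
|c_{\pm(m-j)}|\le C\sqrt{m/(m-j)}\le C\sqrt{j+1}\qquad(0\le j<m),
\]
and $\sum_j|c_j|\le Cm$. Put $p_m=\sum_{j=1}^mc_jw^j$. From \eqref{orth}, \eqref{prod} and \eqref{hankel},
\[
\Big|\int fp_m\ov w^{\,l}\Big|\le CmR^{\max(m,l)}\qquad(l\ge1).
\]
In the same way, this estimate holds for $f(\ov w)$ and $\sum_{j=1}^mc_{-j}w^j$. By Lemma \ref{lem:toep}, all four coefficients in \eqref{norm} tend to zero along $\mathcal M$. This is a contradiction, so $f=0$.

{\bf Sound-soft $D$.} Take $U$ from Lemma \ref{lem:limit}(i). Then $c_m=c_{-m}$, and by \eqref{low} we may normalise this coefficient to be $1$.

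If $\pa D$ is analytic, $\Psi$ extends univalently to $|w|>\rho$ for some $\rho<1$. The Grunsky inequality for $\Psi(\rho w)$ gives $|\Gamma_{jl}|\le\rho^{j+l}$. By \eqref{grunsky} and $\|\Gamma\|<1$, we get $\sum_{|j|<m}|c_j|\le Cm\rho^m$.

If $D$ is symmetric about a line parallel to $d$, then $\Gamma$ is real. Subtracting the two equations in \eqref{grunsky} and using $\|\Gamma\|<1$ gives $c_j=c_{-j}$ for all $j$. By induction on $m$, $g_m+g_{-m}\in\Z$.

In either case, \eqref{orth} and \eqref{prod} give a number $\rho_1<1$ such that
\[
\Big|\int f\,(w^m+\ov w^{\,m})\,\ov w^{\,l}\Big|\le C\rho_1^mR^{m+l}\qquad(l\ge m-1\geq 1).
\]
Subtract the integral for $(m,l+1)$ from the one for $(m+1,l)$, and take $l=m+j$. For each fixed $j\ge0$, this gives
\[
\int f\,(w-\ov w)\,\ov w^{\,j}\,|w|^{2m}=O\big((\rho_1R^2)^m\big).
\]
The same argument applies with $w^j$ in place of $\ov w^{\,j}$. By (M), all Fourier coefficients of $f\,\Im w$ vanish on almost every circle with $|w|^2>\rho_1R^2$. Hence $f=0$ there, which contradicts the definition of $R$.
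\end{proof}

\subsection{Recovery of a potential}

Theorem \ref{thm:log} also applies to the Schr\"odinger equation $(\Delta+k^2-q)u=0$ in $\R^n$, with the same incident wave and radiation condition.

\begin{theorem}\label{thm:pot}
Let $n\ge2$ be even, and let $q,\wh q\in C_c^\infty(\R^n)$ be real-valued. Suppose that, for one incident direction $d$, their far-field patterns agree on a nonempty open subset of $\mathbb S^{n-1}\times\R_+$. Then $q=\wh q$.
\end{theorem}

\begin{proof}
Choose a central ball that contains both supports, and in which $0$ is not a Dirichlet eigenvalue of $-\Delta+q$ or $-\Delta+\wh q$. Each eigenvalue decreases strictly with the radius, so only countably many radii are excluded. Rescale this ball to $B$.

Define $A(k)$ and $\wh A(k)$ by the Dirichlet-to-Neumann maps of the two Schr\"odinger equations. They are again smoothing, and even and holomorphic near $k=0$. The proofs of Lemma \ref{lem:rep} and Theorem \ref{thm:log} use only these properties, \eqref{split}, uniqueness for the forward problem and analyticity in $k$. Hence the far-field patterns agree for both incident directions $d$ and $-d$, for all observation directions and all $k>0$.

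By \cite[Theorem 1.1]{RS}, two real potentials in $C_c^\infty(\R^n)$, $n\ge2$, with this property are equal.
\end{proof}

\section{Discussions}

One would like to know that the data determine every scatterer $(D,\mathcal B,V)$ for $n=2,3$. Theorem \ref{thm:obs} proves this for $D$ and $\mathcal B$. Theorem \ref{thm:med} proves it in full for planar sound-hard obstacles. Three cases of the recovery of $V$ are left open.

The first is $n=3$. In odd dimensions the fundamental solution has no logarithmic branch point, and we have no substitute for Theorem \ref{thm:log}. For the same reason, Theorem \ref{thm:pot} says nothing about odd dimensions.

The second is a planar sound-soft obstacle that is neither analytic nor symmetric. Constants do not satisfy the Dirichlet condition, so \eqref{hankel} is unavailable. Our replacement for it needs symmetry or exponential decay of the Grunsky coefficients. For such obstacles, and in three dimensions, our results do not improve on the recovery of harmonic media in \cite{LL}.

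The third is a planar, real, sign-changing medium without an obstacle, for which the form in Theorem \ref{thm:med}(iii) degenerates for infinitely many $m$.

Finally, the proofs use analytic continuation in $k$, and we claim no stability estimate.

\begin{thebibliography}{99}
\bibitem{BC} J. A. Barcel\'o, C. Castro, T. Luque, C. J. Mero\~no, A. Ruiz and M. C. Vilela, Uniqueness for the inverse fixed angle scattering problem, arXiv:1811.03443.
\bibitem{dB} L. de Branges, \emph{Hilbert Spaces of Entire Functions}, Prentice-Hall, 1968.
\bibitem{CH} T. J. Christiansen and P. D. Hislop, Some remarks on resonances in even-dimensional Euclidean scattering, arXiv:1307.5822.
\bibitem{CK} D. Colton and R. Kress, \emph{Inverse Acoustic and Electromagnetic Scattering Theory}, 3rd ed., Springer, 2013.
\bibitem{Ha} P. H\"ahner, A uniqueness theorem for an inverse scattering problem in an exterior domain, \emph{SIAM J. Math. Anal.} 29 (1998), 1118--1128.
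\bibitem{HZ} G. Hu, Y. Zhang, T. Zheng and J. Zou, A Paley--Wiener-type theorem with applications to inverse medium scattering for the Schr\"odinger equation, arXiv:2610.39142.
\bibitem{Is} V. Isakov, On uniqueness of obstacles and boundary conditions from restricted dynamical and scattering data, \emph{Inverse Probl. Imaging} 2 (2008), 151--165.
\bibitem{JK} D. Jerison and C. Kenig, The Neumann problem on Lipschitz domains, \emph{Bull. Amer. Math. Soc.} 4 (1981), 203--207.
\bibitem{LL} H. Liu and X. Liu, Recovery of an embedded obstacle and its surrounding medium by formally-determined scattering data, arXiv:1610.05836.
\bibitem{Lu} D. H. Luecking, Finite rank Toeplitz operators on the Bergman space, \emph{Proc. Amer. Math. Soc.} 136 (2008), 1717--1723.
\bibitem{MPS} S. Ma, L. Potenciano-Machado and M. Salo, Fixed angle inverse scattering for sound speeds close to constant, arXiv:2109.07761.
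\bibitem{Na} A. Nachman, Reconstructions from boundary measurements, \emph{Ann. of Math.} 128 (1988), 531--576.
\bibitem{ORS} L. Oksanen, Rakesh and M. Salo, Rigidity for fixed angle inverse scattering for Riemannian metrics, \emph{SIAM J. Math. Anal.} 58 (2026), 308--334.
\bibitem{Po} Ch. Pommerenke, \emph{Univalent Functions}, Vandenhoeck \& Ruprecht, 1975.
\bibitem{RS} Rakesh and M. Salo, Fixed angle inverse scattering for almost symmetric or controlled perturbations, \emph{SIAM J. Math. Anal.} 52 (2020), 5467--5499; arXiv:1905.03974.
\bibitem{Ra} A. G. Ramm, Uniqueness theorems for inverse obstacle scattering problems in Lipschitz domains, \emph{Appl. Anal.} 59 (1995), 377--383.
\bibitem{St} P. Stefanov, Generic uniqueness for two inverse problems in potential scattering, \emph{Comm. Partial Differential Equations} 17 (1992), 55--68.
\bibitem{SW} A. Strohmaier and A. Waters, Geometric and obstacle scattering at low energy, arXiv:1907.01444.
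\bibitem{Ve} G. Verchota, Layer potentials and regularity for the Dirichlet problem for Laplace's equation in Lipschitz domains, \emph{J. Funct. Anal.} 59 (1984), 572--611.
\end{thebibliography}

\end{document}
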